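\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{algorithm}
\usepackage{algorithmic}

\newtheorem{pro}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newcommand{\E}{\mathsf{E}}
\newcommand{\Pp}{\mathsf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\title{Surprise sampling for sums of submodular functions: sparsifiers of nearly optimal size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kenneth and Krauthgamer (2024) showed that every sum of nonnegative submodular functions on $n$ elements is approximated within a factor $1\pm\eps$, on all subsets at once, by a reweighted subsample of $O(n^3/\eps^2)$ terms. Directed graphs require $\Omega(n^2)$ terms, and the correct exponent was left open. This paper shows that it is two. As in the surprise sampling of Shen, Chen and Yu (2020), a term is retained with probability proportional to its loss at a pilot, and is weighted by the inverse of that probability. With $2n$ pilots obtained by penalized minimization, $O(n^2\log n/\eps^2)$ terms suffice and can be found in polynomial time. A lower bound of $\Omega(n^2/\eps^2)$ for $\eps\geqslant n^{-1/2}$ shows that only the logarithm can be improved. We also treat sums of $p$-th powers of arbitrary seminorms on $\R^n$. Nearly linear size is impossible for every $p>1$, and for $p\geqslant2$ and small fixed $\eps$ the optimal size is $n^{(p+1)/2}$ up to a logarithm. In particular, spectral sparsifiers of submodular hypergraphs can be polynomially larger than cut sparsifiers.
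\end{abstract}

\noindent{\em MSC:} 68Q25, 90C27, 62D05\\
\noindent{\em Some key words}: Horvitz--Thompson estimator, Pilot estimate, Sparsification, Submodular hypergraph, Sums of norms.

\section{Introduction}

Many objectives in data analysis are sums with one term for each observation. In clustering, segmentation and data summarization, the unknown is a subset of a ground set and the terms are submodular. Their number may far exceed the size $n$ of the ground set, and every evaluation of the objective must visit all of them. One would like to keep a small weighted subsample that approximates the objective on every subset. Such a subsample is called a sparsifier. Once computed, it can replace the data under any constraint on the subset.

The best understood example is the cut function of an undirected graph. Bencz\'ur and Karger (1996) showed that $O(n\log n/\eps^2)$ edges suffice for relative error $\eps$, and Batson et al. (2012) removed the logarithm. Chen et al. (2020) extended the first bound to hypergraphs. Jambulapati et al. (2023) obtained nearly linear size for all sums of seminorms, and hence for symmetric submodular functions. Khanna et al. (2024) did the same for monotone submodular functions. Without symmetry or monotonicity more terms are needed, since no arc can be dropped from a complete bipartite directed graph. For directed hypergraphs, nearly quadratic size is attainable (Oko et al., 2023; Khanna et al., 2024).

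The general case has remained open. Rafiey and Yoshida (2022) gave a bound that depends on the number of vertices of the base polytopes. Kenneth and Krauthgamer (2024) proved the bound $O(n^3/\eps^2)$, the best known to us, and left the gap between $n^2$ and $n^3$. Their proof uses sensitivity sampling (Langberg and Schulman, 2010). The sensitivity of a term is its largest possible share of the sum. The sensitivities add up to $O(n^2)$, and a union bound over $2^n$ subsets costs a further factor $n$.

Our design has a parallel in statistical subsampling. Extending Fithian and Hastie (2014), Shen et al. (2020) retain an observation with probability proportional to how surprising it is at a pilot estimate, and then apply the weights of Horvitz and Thompson (1952). Their aim is the asymptotic variance of one smooth estimator. Ours is uniform approximation of a discrete objective. For each element we fit a pilot that is forced to contain it, and another that is forced to omit it. The surprise of a term is its total loss at these pilots. This score controls more than the size of the term. It bounds the error made when a subset is described by only a few of its elements, and this removes the factor $n$.

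The results can be summarized as follows.
\begin{itemize}
\item[] (i) Every sum of nonnegative submodular functions has a sparsifier with $O(n^2\log n/\eps^2)$ terms. It is found in randomized polynomial time from value oracles.
\item[] (ii) Some sums require $\Omega(n^2\min\{n,\eps^{-2}\})$ terms. Thus (i) is optimal in both parameters, up to $\log n$, for $\eps\geqslant n^{-1/2}$.
\item[] (iii) The pilots may be fitted to any crude submodular approximation of the sum. The cost is linear in the approximation factor.
\item[] (iv) For monotone functions, one pilot gives $O(n\log n/\eps^2)$ terms.
\item[] (v) Jambulapati et al. (2023) obtain nearly linear size for sums of $p$-th powers of seminorms under a uniform smoothness assumption. We show that the assumption cannot be dropped for any $p>1$, and we determine the optimal exponent for all $p\geqslant2$.
\end{itemize}

The paper is organized as follows. Section 2 fixes the notation. Section 3 constructs the sampling design, and Section 4 states its guarantees and the lower bounds. Section 5 works through examples, Section 6 gives applications, and Section 7 lists what remains open. All proofs are in the Appendix.

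\section{Notation and problem setting}

Let $V$ have $n\geqslant2$ elements. A function $f:2^V\to[0,\infty)$ is submodular if
\[
f(S)+f(T)\geqslant f(S\cup T)+f(S\cap T)\qquad\mbox{for all }S,T\subseteq V.
\]
As $f$ is nonnegative, both $f(S\cup T)$ and $f(S\cap T)$ are at most $f(S)+f(T)$. The data are submodular functions $f_1,\ldots,f_m$, given by value oracles, and $F=\sum_if_i$. For $\eps\in(0,1)$, weights $w_i\geqslant0$ form an \emph{$\eps$-sparsifier} if
\begin{equation}\label{eq:sp}
\Big|\sum_{i=1}^mw_if_i(S)-F(S)\Big|\leqslant\eps F(S)\qquad\mbox{for all }S\subseteq V.
\end{equation}
Its size is the number of nonzero weights. Sparsifiers of other sums of nonnegative functions are defined in the same way.

We call $f$ normalized if $f(\emptyset)=f(V)=0$. The general case reduces to this one. Add two elements $s,t$, put $f'(S)=f(S\cap V)$, and then reset $f'$ to zero at $\emptyset$ and at $V\cup\{s,t\}$. For incomparable $S,T$, the reset can only lower the right side of the submodular inequality. So $f'$ is submodular, and $f(S)=f'(S\cup\{s\})$. Except in Corollaries \ref{cor1} and \ref{cor2}, all $f_i$ are normalized.

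Write $\bar f(S)=f(V\setminus S)$, which is again submodular. We call $f$ symmetric if $\bar f=f$. The Lov\'asz extension of a normalized $f$ is $\hat f(x)=\int_{-\infty}^\infty f(\{v:x_v>t\})\,dt$. It agrees with $f$ on indicator vectors, and it is a seminorm when $f$ is symmetric. A \emph{spectral} sparsifier is a sparsifier of $\sum_i\hat f_i(x)^2$ over $x\in\R^V$.

Given probabilities $\pi_i$, we draw independent $\Delta_i\sim\mbox{Bernoulli}(\pi_i)$ and use the Horvitz--Thompson (HT) weights $w_i=\Delta_i/\pi_i$. Terms that vanish identically are discarded. Logarithms are natural, and $a\wedge b=\min\{a,b\}$.

\section{The sampling design}

\subsection{Pilots and scores}

The pilots are fitted to a normalized submodular function $P$ with
\begin{equation}\label{eq:pilot}
F\leqslant P\leqslant\kappa F
\end{equation}
for a known $\kappa\geqslant1$. One may always take $P=F$ and $\kappa=1$. For $R\subseteq V$ and $\theta\geqslant0$, define
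\[
C(R,\theta)=\mbox{the smallest minimizer of }P(T)+\theta|T|\mbox{ over }T\supseteq R.
\]
Define $\bar C(R,\theta)$ in the same way from $\bar P$. These sets are unique and shrink as $\theta$ grows (Lemma \ref{lem1}). Such chains are classical in submodular optimization; see Fujishige (1980).

For $u\in V$, the path $\theta\mapsto C(\{u\},\theta)$ is the pilot forced to contain $u$. The complement of $\bar C(\{u\},\theta)$ is the pilot forced to omit $u$. The surprise score of term $i$ is its loss along all $2n$ paths:
\begin{equation}\label{eq:score}
s_i=\sum_{u\in V}\int_0^\infty\Big[f_i\big(C(\{u\},\theta)\big)+\bar f_i\big(\bar C(\{u\},\theta)\big)\Big]\frac{d\theta}{\theta^2}.
\end{equation}
The proposed design is
\begin{equation}\label{eq:design}
\pi_i=(\lambda s_i)\wedge1,
\end{equation}
where $\lambda$ sets the sampling rate.

\begin{pro}\label{pro1}
The scores satisfy $\sum_{i=1}^ms_i\leqslant2n(n-1)$.
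\end{pro}

\subsection{Short descriptions of a subset}

For disjoint $A,B\subseteq V$, let
\[
g_i(A,B)=\min\{f_i(W):A\subseteq W\subseteq V\setminus B\}.
\]
This is the least loss compatible with knowing that $A$ lies inside the subset and $B$ lies outside. It is nondecreasing in both arguments, and $g_i(\emptyset,\emptyset)=0$. Kenneth and Krauthgamer (2024) use it with singletons $A$ and $B$. We use it at every size.

\begin{pro}\label{pro2}
Let $\emptyset\neq S\subsetneq V$. There are sets $A(\theta)\subseteq S$ and $B(\theta)\subseteq V\setminus S$, nonincreasing and right-continuous in $\theta\geqslant0$, such that
\begin{equation}\label{eq:length}
\int_0^\infty\big(|A(\theta)|+|B(\theta)|\big)\,d\theta\leqslant2\kappa F(S)
\end{equation}
and, for every $i$ and every $\theta\geqslant0$,
\begin{equation}\label{eq:approx}
0\leqslant f_i(S)-g_i\big(A(\theta),B(\theta)\big)\leqslant\theta s_i.
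\end{equation}
\end{pro}

\noindent The same sets serve all $m$ terms. Take $\kappa=1$ and $\theta=2F(S)/k$. Then at most $k$ elements determine each $f_i(S)$ up to $2s_iF(S)/k$. There are only $n^{O(k)}$ descriptions of this length. As $k$ grows, the union bound becomes more expensive at the same rate as the remaining error becomes smaller.

\subsection{Powers of seminorms}

Let $N_1,\ldots,N_m$ be seminorms on $\R^n$, let $p\geqslant2$, and put $N=(\sum_iN_i^p)^{1/p}$. After passing to a quotient space, $N$ is a norm. Let $K$ be its unit ball. Here we use two random pilots.

The first, $Y$, follows a $D$-optimal design on $K$. By Kiefer and Wolfowitz (1960), $Y\in K$ and $x^\top M^{-1}x\leqslant n$ for all $x\in K$, where $M=\E(YY^\top)$. The second, $X$, has density proportional to $e^{-N(x)}$, as in Jambulapati et al. (2023). The score is
\begin{equation}\label{eq:normscore}
\sigma_i=\E\big[N_i(Y)^p\big]+\big(\E[N_i(X)]/n\big)^p.
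\end{equation}
Put $\|x\|_*=\max_iN_i(x)/\sigma_i^{1/p}$. Let $\mathcal{N}(\delta)$ be the largest number of points of $K$ at mutual $\|\cdot\|_*$-distance greater than $\delta$.

\begin{pro}\label{pro3}
We have $\sum_i\sigma_i\leqslant2$ and $\|x\|_*\leqslant\sqrt n$ on $K$. For $0<\delta\leqslant\sqrt n$,
\[
\log\mathcal{N}(\delta)\leqslant\min\big\{n\log(1+2\sqrt n/\delta),\ c\,n\log(2m)/\delta\big\},
\]
where $c$ is an absolute constant.
\end{pro}

\subsection{The algorithm}

Algorithm \ref{alg} implements the design (\ref{eq:design}). Each pilot path is a chain $T_0\supsetneq\cdots\supsetneq T_l$, with $T_a$ optimal for $\theta\in[\vartheta_a,\vartheta_{a+1})$, where $\vartheta_0=0$ and $\vartheta_{l+1}=\infty$. Since $P(T_0)=0$, the integral of $f_i$ along the path is
\[
\sum_{a=1}^lf_i(T_a)\big(\vartheta_a^{-1}-\vartheta_{a+1}^{-1}\big).
\]

\begin{algorithm}
\caption{Surprise sampling for a submodular sum}\label{alg}
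\begin{algorithmic}[1]
\REQUIRE oracles for $f_1,\ldots,f_m$, a function $P$ satisfying (\ref{eq:pilot}), and $\eps,\delta\in(0,1)$.
\ENSURE weights $w_1,\ldots,w_m$.
\STATE For each $u\in V$, compute the chains $C(\{u\},\cdot)$ and $\bar C(\{u\},\cdot)$.
\STATE Compute the scores (\ref{eq:score}), and discard the terms with $s_i=0$.
\STATE Set $L=\log((8n+2)/\delta)$, $\lambda=64\kappa L/\eps^2$ and $\pi_i=(\lambda s_i)\wedge1$.
\STATE Draw independent $\Delta_i\sim\mbox{Bernoulli}(\pi_i)$ and return $w_i=\Delta_i/\pi_i$.
\end{algorithmic}
\end{algorithm}

A chain is found by the method of Eisner and Severance (1976). Start from its two ends, $C(\{u\},0)$ and $\{u\}$. Given two known members, minimize at the value of $\theta$ where their objectives agree. This either reveals a member between them or certifies a breakpoint. Hence each chain needs $O(n)$ computations of a smallest minimizer, and each of these takes strongly polynomial time (Schrijver, 2000).

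\section{Size and accuracy of the subsample}

We begin with the guarantee for a general pilot function.

\begin{thm}\label{thm1}
With probability at least $1-\delta$, Algorithm \ref{alg} returns an $\eps$-sparsifier. Its expected size is at most
\[
128\,\kappa\,n(n-1)\,\eps^{-2}\log\frac{8n+2}{\delta}.
\]
\end{thm}

\noindent The function $P$ may depend on the data in any way, provided the $\Delta_i$ are drawn afterwards. As in Shen et al. (2020), a poor pilot costs efficiency but not validity. Taking $P=F$ settles the question of Kenneth and Krauthgamer (2024).

\begin{cor}\label{cor1}
Every sum of nonnegative submodular functions on $n$ elements has an $\eps$-sparsifier of size $O(n^2\log n/\eps^2)$. One is found with probability at least $2/3$ using $m\cdot\mathrm{poly}(n)$ oracle calls and arithmetic operations.
\end{cor}

\begin{cor}\label{cor2}
If every $f_i$ is submodular and nondecreasing with $f_i(\emptyset)=0$, the size can be reduced to $O(n\log n/\eps^2)$.
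\end{cor}

The next theorem shows that neither $n^2$ nor $\eps^{-2}$ can be improved in Corollary \ref{cor1}.

\begin{thm}\label{thm2}
For $n\geqslant3$ and $0<\eps\leqslant1/2$, there is a sum of normalized submodular functions, each depending on three elements, all of whose $\eps$-sparsifiers have size $\Omega(n^2\min\{n,\eps^{-2}\})$.
\end{thm}

We now turn to powers. In the next two theorems $p$ is fixed, and the implied constants depend only on $p$.

\begin{thm}\label{thm3}
Let $p\geqslant2$. For any seminorms $N_1,\ldots,N_m$ on $\R^n$, the sum $\sum_iN_i^p$ has an $\eps$-sparsifier of size $O(n^{(p+1)/2}\eps^{-2}\log(n/\eps))$.
\end{thm}

\begin{thm}\label{thm4}
Let $p\geqslant1$ and let $n$ be large.
\begin{enumerate}[1)]
\item There are normalized symmetric submodular $f_i$ on $n$ elements such that every $0.01$-sparsifier of $\sum_if_i(S)^p$ has size $\Omega(n^{(p+1)/2})$.
\item There are normalized submodular $f_i$ on $n$ elements such that every $0.01$-sparsifier of $\sum_if_i(S)^p$ has size $\Omega(n^{(p+3)/2})$.
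\end{enumerate}
\end{thm}

\noindent The Lov\'asz extensions in part 1) are seminorms. So sums of $p$-th powers of seminorms do not in general have nearly linear sparsifiers when $p>1$, and the exponent in Theorem \ref{thm3} is optimal. The covering argument for Theorem \ref{thm3} is due to Jambulapati et al. (2023). For $p=2$ the upper bound is essentially contained in their work, and our contribution there is the matching lower bound.

\section{Worked examples}

The following examples are exact calculations. The last two are the instances behind the lower bounds.

\medskip
\noindent{\it Example 1: Complete bipartite directed graph}

Let $V=U\cup W$, with one term $f_{uw}(S)=1\{u\in S,\,w\notin S\}$ for each $u\in U$ and $w\in W$. Take $P=F$. Then $C(\{u\},\theta)$ equals $\{u\}\cup W$ for $\theta<1$ and $\{u\}$ for $\theta\geqslant1$. The path from $u$ therefore contributes $\int_1^\infty\theta^{-2}d\theta=1$ to the score of each arc leaving $u$. The paths from the heads contribute another $1$. Every score equals $2$, and every arc is kept, as it must be.

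\medskip
\noindent{\it Example 2: Directed hyperedges of size three}

Let $U,V_1,V_2$ be disjoint sets of size $r=\lfloor n/3\rfloor$. For $u\in U$, $x\in V_1$ and $y\in V_2$, put
\begin{equation}\label{eq:ex2}
f_{uxy}(S)=1\{u\in S\}\cdot1\{\{x,y\}\not\subseteq S\}.
\end{equation}
These functions are submodular by Lemma \ref{lem2}. At $S=\{u\}\cup(V_1\setminus\{x\})\cup V_2$, exactly $r$ terms are nonzero, so every sensitivity is at least $1/r$. Sensitivity sampling multiplies this by $n/\eps^2$ and keeps all $r^3$ terms. By symmetry and Proposition \ref{pro1}, each surprise score is $O(1/n)$. Our design keeps each term with probability $O(\log n/(n\eps^2))$. Theorem \ref{thm2} is proved on this instance.

\medskip
\noindent{\it Example 3: Matroids on lines}

Take the $n=q^2$ points of an affine plane and $\Theta(q^2)$ of its lines. On each line we place $\Theta(q)$ matroids, whose ranks can be varied independently by a constant factor on subsets of size $\Theta(q)$. Such a subset meets any other line in at most one point. In a sum of ranks the other lines dominate, and few terms are needed. In a sum of squared ranks the line itself dominates, so a constant fraction of its matroids must be kept. This gives $\Omega(q^3)=\Omega(n^{3/2})$ terms, which is Theorem \ref{thm4} for $p=2$.

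\section{Applications}

\noindent{\it Constrained submodular optimization}

A sparsifier does not depend on the constraint. For any family of feasible sets, an $\alpha$-approximate minimizer of the sparsifier is an $\alpha(1+\eps)/(1-\eps)$-approximate minimizer of $F$. The analogous statement holds for maximization. After one application of Corollary \ref{cor1}, each evaluation visits $O(n^2\log n/\eps^2)$ terms, whatever the value of $m$.

\medskip
\noindent{\it Directed hypergraphs}

A directed hyperedge is cut by $S$ when its tail meets $S$ and its head is not contained in $S$. The indicator of this event is submodular, and (\ref{eq:ex2}) is of this form. For $n^{-1/2}\leqslant\eps\leqslant1/2$, the optimal size of a directed hypergraph cut sparsifier therefore lies between $\Omega(n^2/\eps^2)$ and $O(n^2\log n/\eps^2)$. The lower bound also applies to spectral sparsifiers, for which Oko et al. (2023) proved $\Omega(n^2/\eps)$.

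\medskip
\noindent{\it Spectral sparsification of submodular hypergraphs}

The energy $\sum_i\hat f_i(x)^2$ underlies the submodular Laplacians of Li and Milenkovic (2018) and Yoshida (2019). For graphs, cut and spectral sparsifiers have the same optimal size. Here they do not. Take $\eps=0.01$ and ignore logarithms. For symmetric functions, the optimal sizes are $n$ for cuts and $n^{3/2}$ for the energy, by Jambulapati et al. (2023) and Theorems \ref{thm3} and \ref{thm4}. For general functions, cuts need $n^2$ terms, while the energy needs at least $n^{5/2}$.

\section{Conclusion and discussion}

Sampling in proportion to the loss at suitable pilots gives sparsifiers of nearly optimal size for all sums of nonnegative submodular functions. The sensitivity of a term bounds only its value. Its surprise score bounds its approximation error at every description length, and the two kinds of score have the same total order.

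Three questions remain. First, Corollary \ref{cor1} and Theorem \ref{thm2} differ by a factor $\log n$. Second, for seminorms and $1<p<2$ we prove only the lower bound $n^{(p+1)/2}$. Third, we have no upper bound matching $n^{5/2}$ for spectral sparsifiers of general submodular functions.

\appendix

\section{Appendix}

\subsection{Proof of the propositions}

\begin{lem}\label{lem1}
Let $P\geqslant0$ be submodular with $P(V)=0$, and let $R\subseteq V$.
\begin{enumerate}[(a)]
\item The set $C(R,\theta)$ is unique. If $R\subseteq R'$ and $\theta\geqslant\theta'$, then $C(R,\theta)\subseteq C(R',\theta')$.
\item The map $\theta\mapsto C(R,\theta)$ is right-continuous, and $\int_0^\infty|C(R,\theta)\setminus R|\,d\theta=P(R)$.
\item $\int_0^\infty P(C(R,\theta))\,\theta^{-2}\,d\theta\leqslant n-|R|$.
\end{enumerate}
\end{lem}

\noindent{\it Proof:} \ (a) Put $h_\theta(T)=P(T)+\theta|T|$. Let $T$ and $T'$ be minimizers of least cardinality for $(R,\theta)$ and $(R',\theta')$. Submodularity gives
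\[
h_\theta(T\cap T')+h_{\theta'}(T\cup T')\leqslant h_\theta(T)+h_{\theta'}(T')-(\theta-\theta')|T\setminus T'|.
\]
Since $T\cup T'\supseteq R'$, we have $h_{\theta'}(T\cup T')\geqslant h_{\theta'}(T')$. Hence $h_\theta(T\cap T')\leqslant h_\theta(T)$. As $T\cap T'\supseteq R$, minimality forces $T\subseteq T'$. The case $(R,\theta)=(R',\theta')$ gives uniqueness.

(b) The function $\varphi(\theta)=\min_{T\supseteq R}\{P(T)+\theta|T\setminus R|\}$ is concave and piecewise linear. Its right derivative is $|C(R,\theta)\setminus R|$, so this cardinality is right-continuous. By (a), so is the set. Also $\varphi(0)=0$, and $\varphi(\theta)=P(R)$ for large $\theta$. Integrating the derivative gives the identity.

(c) Away from the breakpoints, $P(C(R,\theta))=\varphi-\theta\varphi'=-\theta^2(\varphi/\theta)'$. The integral is therefore $\lim_{\theta\downarrow0}\varphi(\theta)/\theta=|C(R,0)\setminus R|$. \qed

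\medskip
\noindent{\it Proof of Proposition \ref{pro1}:} \ Sum (\ref{eq:score}) over $i$ and use $F\leqslant P$. By Lemma \ref{lem1}(c), applied to $P$ and to $\bar P$, each of the $2n$ integrals is at most $n-1$. \qed

\medskip
\noindent{\it Proof of Proposition \ref{pro2}:} \ Define
\[
B(\theta)=C(S,\theta)\setminus S,\qquad A(\theta)=\bar C(V\setminus S,\theta)\cap S.
\]
By Lemma \ref{lem1}, both are nonincreasing and right-continuous. The integral in (\ref{eq:length}) equals $P(S)+\bar P(V\setminus S)=2P(S)\leqslant2\kappa F(S)$. The lower bound in (\ref{eq:approx}) holds because $W=S$ is admissible in the definition of $g_i$.

For the upper bound, fix $i$ and $\theta>0$. Let $s_{iu}$ and $\bar s_{iu}$ be the two integrals that $u$ contributes to (\ref{eq:score}). The measure $\theta\vartheta^{-2}d\vartheta$ is a probability measure on $[\theta,\infty)$. So for each $u\in S$ there is $\vartheta_u\geqslant\theta$ with
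\[
f_i\big(C(\{u\},\vartheta_u)\big)\leqslant\theta s_{iu}.
\]
Let $S^+=\bigcup_{u\in S}C(\{u\},\vartheta_u)$. By Lemma \ref{lem1}(a) and subadditivity,
\[
S\subseteq S^+\subseteq S\cup B(\theta),\qquad f_i(S^+)\leqslant\theta\sum_{u\in S}s_{iu}.
\]
Apply the same argument to $\bar f_i$ and $V\setminus S$, and take complements. This gives a set $S^-$ with
\[
S\setminus A(\theta)\subseteq S^-\subseteq S,\qquad f_i(S^-)\leqslant\theta\sum_{u\notin S}\bar s_{iu}.
\]

Now let $A(\theta)\subseteq W\subseteq V\setminus B(\theta)$. Then $A(\theta)\subseteq W\cap S^+\subseteq S$, and so
\[
S=(W\cap S^+)\cup S^-.
\]
It follows that $f_i(S)\leqslant f_i(W)+f_i(S^+)+f_i(S^-)\leqslant f_i(W)+\theta s_i$. Minimizing over $W$ proves (\ref{eq:approx}) for $\theta>0$. The case $\theta=0$ follows by right-continuity. \qed

\medskip
\noindent{\it Proof of Proposition \ref{pro3}:} \ Since $Y\in K$, we have $\sum_i\E N_i(Y)^p\leqslant1$. The variable $N(X)$ has the Gamma$(n,1)$ distribution. Minkowski's inequality then gives $\sum_i(\E N_i(X))^p\leqslant(\E N(X))^p=n^p$. Hence $\sum_i\sigma_i\leqslant2$.

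For $x\in K$, write $x=\E[Y\,(Y^\top M^{-1}x)]$. By convexity, the Cauchy--Schwarz inequality and $p\geqslant2$,
\[
N_i(x)\leqslant\big(\E N_i(Y)^2\big)^{1/2}\big(x^\top M^{-1}x\big)^{1/2}\leqslant\sqrt n\,\sigma_i^{1/p}.
\]
Thus $\|x\|_*\leqslant\sqrt n$ on $K$. The first bound on $\mathcal{N}(\delta)$ follows by comparing volumes.

For the second, we use the inequality of Borell (1974). For a log-concave vector $X$ and a seminorm $N_i$, it states that $\Pp(N_i(X)>t\,\E N_i(X))\leqslant2e^{-c_0t}$, with $c_0>0$ absolute. Since $\E N_i(X)\leqslant n\sigma_i^{1/p}$, a union bound shows that $D=\{\|x\|_*\leqslant\rho\}$ has probability at least $1/2$ for $\rho=c_1n\log(2m)$, where $c_1\geqslant2$ is absolute.

Let $x_1,\ldots,x_k\in K$ be at mutual distance greater than $\delta$, and put $t=2\rho/\delta$. The sets $tx_a+D$ are disjoint. Each has probability at least $e^{-t}/2$, because $N(y+tx_a)\leqslant N(y)+t$. Therefore $\log k\leqslant\log2+2\rho/\delta\leqslant3\rho/\delta$. \qed

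\subsection{Proof of the theorems and corollaries}

\noindent{\it Proof of Theorem \ref{thm1}:} \ The expected size is at most $\lambda\sum_is_i$, so its bound follows from Proposition \ref{pro1}. By (\ref{eq:approx}) with large $\theta$, a term with $s_i=0$ vanishes identically. We may thus assume that all $\pi_i>0$.

For $j\geqslant1$, let $\mathcal{Q}_j$ be the set of quadruples $Q=(A',B',A,B)$ with $A'\subseteq A$, $B'\subseteq B$, $A\cap B=\emptyset$ and $|A|+|B|<2^j$. Then $|\mathcal{Q}_j|\leqslant(4n+1)^{2^j}$. For $Q\in\mathcal{Q}_j$, put
\[
d_i(Q)=g_i(A,B)-g_i(A',B')\geqslant0,\qquad D(Q)=\sum_id_i(Q),\qquad\rho(Q)=\max_{i:\pi_i<1}\frac{d_i(Q)}{\pi_i},
\]
where an empty maximum is zero. The variables $(w_i-1)d_i(Q)$ are independent and centered. They are bounded by $\rho(Q)$, and their total variance is at most $\rho(Q)D(Q)$. By Bernstein's inequality with $t_j=2^jL$,
\begin{equation}\label{eq:bern}
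\Big|\sum_i(w_i-1)d_i(Q)\Big|\leqslant\sqrt{2\rho(Q)D(Q)t_j}+\tfrac23\rho(Q)t_j
\end{equation}
except with probability $2e^{-t_j}$. The total failure probability over all $j$ and $Q$ is at most $2\sum_{j\geqslant1}(\delta/2)^{2^j}\leqslant\delta$. Assume from now on that (\ref{eq:bern}) always holds.

The sets $\emptyset$ and $V$ satisfy (\ref{eq:sp}) trivially, so fix any other $S$. Take $A(\theta)$ and $B(\theta)$ from Proposition \ref{pro2}, and put $k(\theta)=|A(\theta)|+|B(\theta)|$. Choose $J$ with $2^J>n$. For $0\leqslant j\leqslant J$, define
\[
\theta_j=\min\{\theta\geqslant0:k(\theta)<2^j\},\qquad A_j=A(\theta_j),\qquad B_j=B(\theta_j).
\]
The minimum exists by right-continuity and (\ref{eq:length}). We have $A_0=B_0=\emptyset$ and $\theta_J=0$. If $\theta<\theta_j$ then $k(\theta)\geqslant2^j$, so $\sum_{j:\theta<\theta_j}2^j\leqslant2k(\theta)$. Integrating and using (\ref{eq:length}),
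\begin{equation}\label{eq:dyadic}
\sum_{j=0}^J2^j\theta_j\leqslant4\kappa F(S).
\end{equation}

Let $Q_j=(A_{j-1},B_{j-1},A_j,B_j)\in\mathcal{Q}_j$. By (\ref{eq:approx}) at $\theta=0$, the increments telescope to
\[
\sum_{j=1}^Jd_i(Q_j)=f_i(S),\qquad\sum_{j=1}^JD(Q_j)=F(S).
\]
By (\ref{eq:approx}) at $\theta_{j-1}$, we have $d_i(Q_j)\leqslant f_i(S)-g_i(A_{j-1},B_{j-1})\leqslant\theta_{j-1}s_i$. Hence $\rho(Q_j)\leqslant\theta_{j-1}/\lambda$, and (\ref{eq:dyadic}) gives
\[
\sum_{j=1}^J\rho(Q_j)t_j\leqslant\frac{8\kappa L}{\lambda}F(S)=\frac{\eps^2}{8}F(S).
\]
Summing (\ref{eq:bern}) over $j$ and applying the Cauchy--Schwarz inequality,
\[
\Big|\sum_i(w_i-1)f_i(S)\Big|\leqslant\Big(\frac\eps2+\frac{\eps^2}{12}\Big)F(S)\leqslant\eps F(S).
\]
This proves (\ref{eq:sp}). \qed

\medskip
\noindent{\it Proof of Corollary \ref{cor1}:} \ Normalize as in Section 2, and apply Theorem \ref{thm1} on $n+2$ elements with $P=F$ and $\delta=1/6$. By Markov's inequality, the size exceeds six times its mean with probability at most $1/6$. The chains require $\mathrm{poly}(n)$ evaluations of $F$, and the scores require $O(n^2)$ evaluations of each $f_i$. \qed

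\medskip
\noindent{\it Proof of Corollary \ref{cor2}:} \ Lemma \ref{lem1} applies to $\bar F$, because $\bar F(V)=0$. Let $\bar C$ be the corresponding minimizers, and use the single pilot path $\bar C(\emptyset,\cdot)$:
\[
s_i=\int_0^\infty\bar f_i\big(\bar C(\emptyset,\theta)\big)\theta^{-2}\,d\theta.
\]
By Lemma \ref{lem1}(c), $\sum_is_i\leqslant n$. Given $S$, put $A(\theta)=\bar C(V\setminus S,\theta)\cap S$ and $B(\theta)=\emptyset$. Then $\int_0^\infty|A(\theta)|\,d\theta=F(S)$, and $g_i(A,\emptyset)=f_i(A)$ by monotonicity.

For $\vartheta\geqslant\theta$, Lemma \ref{lem1}(a) gives $S\setminus A(\theta)\subseteq V\setminus\bar C(\emptyset,\vartheta)$. Averaging over $\vartheta$ as before,
\[
0\leqslant f_i(S)-f_i(A(\theta))\leqslant f_i(S\setminus A(\theta))\leqslant\theta s_i.
\]
Thus (\ref{eq:length}) and (\ref{eq:approx}) hold for every $S\subseteq V$, and the proof of Theorem \ref{thm1} applies unchanged. \qed

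\medskip
\noindent{\it Proof of Theorem \ref{thm3}:} \ We use the symmetrization argument of Rudelson (1999). Sample with $\pi_i=(\lambda\sigma_i)\wedge1$, and put
\[
Z=\sup_{x\in K}\Big|\sum_i(w_i-1)N_i(x)^p\Big|.
\]
With independent random signs $\xi_i$,
\[
\E Z\leqslant2\,\E\sup_{x\in K}\Big|\sum_{i:\pi_i<1}\xi_iw_iN_i(x)^p\Big|.
\]
For $x,y\in K$, let $a_i=\max\{N_i(x),N_i(y)\}$. Proposition \ref{pro3} gives $a_i\leqslant\sqrt n\,\sigma_i^{1/p}$. Therefore
\begin{align*}
\sum_{i:\pi_i<1}w_i^2\big(N_i(x)^p-N_i(y)^p\big)^2
&\leqslant p^2\sum_{i:\pi_i<1}w_ia_i^p\cdot\frac{a_i^{p-2}N_i(x-y)^2}{\lambda\sigma_i}\\
&\leqslant2p^2(1+Z)\,\frac{n^{(p-2)/2}}{\lambda}\,\|x-y\|_*^2.
\end{align*}
Conditionally on the sample, apply Dudley's entropy bound (Ledoux and Talagrand, 1991). Since $0\in K$, we obtain
\[
\E Z\leqslant\gamma\sqrt{1+\E Z},\qquad\gamma=O\big(n^{(p-2)/4}\lambda^{-1/2}I\big),\qquad I=\int_0^{\sqrt n}\sqrt{\log\mathcal{N}(\delta)}\,d\delta.
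\]
If $\gamma\leqslant\eps/8$, then $\E Z\leqslant\eps/7$. By Markov's inequality, with positive probability $Z\leqslant\eps$ and the size is at most $4\lambda$. By homogeneity, there is thus an $\eps$-sparsifier of size $O(n^{(p-2)/2}I^2/\eps^2)$.

The two bounds of Proposition \ref{pro3} give $I=O(n)$ and $I=O(n^{3/4}\sqrt{\log(2m)})$. Apply the first with error $\eps/3$, which leaves $O(n^{(p+2)/2}/\eps^2)$ terms. Then apply the second, with error $\eps/3$, to these weighted terms. \qed

\subsection{Proof of the lower bounds}

\begin{lem}\label{lem2}
Let $h$ be nondecreasing and submodular on subsets of $E\subseteq V$, with $h(\emptyset)=0$, and let $u\in V\setminus E$. Then $f(S)=1\{u\in S\}\,h(E\setminus S)$ is normalized and submodular.
\end{lem}

\noindent{\it Proof:} \ If $u$ lies in both $S$ and $T$, the inequality is that of $h$. If it lies in neither, all four values vanish. If it lies in $S$ only, the inequality reads $h(E\setminus S)\geqslant h(E\setminus(S\cup T))$. \qed

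\medskip
\noindent{\it Proof of Theorem \ref{thm2}:} \ We use the instance (\ref{eq:ex2}). The argument adapts the $n/\eps^2$ phenomenon for undirected graphs (Andoni et al., 2016). Fix an $\eps$-sparsifier and an element $u\in U$. Let $W_{xy}$ be the weight of $f_{uxy}$, and write $W(X,Y)=\sum_{x\in X,y\in Y}W_{xy}$.

For $X\subseteq V_1$ and $Y\subseteq V_2$, consider $S=\{u\}\cup X\cup Y$. The true value is $r^2-|X||Y|$, and the weighted value is $W(V_1,V_2)-W(X,Y)$. Comparing with the case $X=\emptyset$ gives
\[
\big|W(X,Y)-|X||Y|\big|\leqslant2\eps r^2.
\]
Hence $\sum_{x,y}\alpha_x\beta_y(W_{xy}-1)\leqslant8\eps r^2$ for all sign vectors $\alpha$ and $\beta$. Take $\beta$ at random and $\alpha$ optimally. The Khintchine inequality $\E|\sum_y\beta_ya_y|\geqslant\|a\|_2/\sqrt2$ (Szarek, 1976) gives
\begin{equation}\label{eq:kh}
\sum_{x\in V_1}\Big(\sum_{y\in V_2}(W_{xy}-1)^2\Big)^{1/2}\leqslant8\sqrt2\,\eps r^2.
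\end{equation}

Taking $X=V_1\setminus\{x\}$ and $Y=V_2$ shows that every row of $W$ has sum at least $r/2$. Put $k=\min\{r/4,\,2^{-13}\eps^{-2}\}$. If a row has fewer than $k$ nonzero entries, then $W_{xy}-1$ sums to more than $r/4$ over these entries. The row then contributes more than $r/(4\sqrt k)$ to (\ref{eq:kh}). If there were $r/2$ such rows, the left side would exceed $r^2/(8\sqrt k)\geqslant8\sqrt2\,\eps r^2$. So $W$ has at least $rk/2$ nonzero entries. Summing over $u$ gives size at least $r^2k/2$. \qed

\medskip

For Theorem \ref{thm4} we need many matroids whose ranks can be prescribed independently. The idea is that of Balcan and Harvey (2018), and the matroids are the elementary split matroids of B\'erczi et al. (2023). We include the short verification.

\begin{lem}\label{lem3}
Let $|E|=q\geqslant32$, $\mu=4\lfloor q/16\rfloor$ and $k=\lfloor\mu/8\rfloor$. There are sets $H_J\subseteq E$ of size $\mu$, indexed by $J\subseteq\{1,\ldots,k\}$, and nondecreasing submodular functions $h_1,\ldots,h_k$, such that:
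\begin{enumerate}[(a)]
\item $h_j(A)\leqslant|A|$ for all $A$, and $h_j(A)=\mu$ if $|A|\geqslant2\mu$;
\item $h_j(H_J)=3\mu/4$ if $j\in J$, and $h_j(H_J)=\mu$ otherwise.
\end{enumerate}
\end{lem}

\noindent{\it Proof:} \ A random $\mu$-subset meets a fixed one in at most $\mu/4$ points on average. By Hoeffding's inequality for sampling without replacement, it meets it in more than $\mu/2$ points with probability at most $e^{-\mu/8}$. A greedy choice therefore gives $2^k\leqslant e^{\mu/8}$ sets $H_J$ with pairwise intersections of size at most $\mu/2$. Put $b=3\mu/4$ and
\[
h_j(A)=\min\Big\{|A|,\ \mu,\ \min_{J\ni j}\big(|A\setminus H_J|+b\big)\Big\}.
\]
Monotonicity, (a) and (b) are immediate. To check submodularity for $A$ and $A'$, consider which terms attain the two minima.

If one of them is $\mu$, use $h_j(A\cup A')\leqslant\mu$ and monotonicity. If both are cardinalities, or both come from the same $H_J$, use the modularity of that term. If they are $|A\setminus H|+b$ and $|A'|$, then
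\[
h_j(A\cup A')+h_j(A\cap A')\leqslant|(A\cup A')\setminus H|+b+|A\cap A'|\leqslant|A\setminus H|+b+|A'|.
\]
If they come from distinct sets $H$ and $H'$, then
\[
h_j(A\cup A')+h_j(A\cap A')\leqslant\mu+|A\setminus H|+|A'\setminus H'|+|H\cap H'|,
\]
and $\mu+|H\cap H'|\leqslant2b$. This covers all cases. \qed

\medskip
\noindent{\it Proof of Theorem \ref{thm4}:} \ Choose a prime $q=\Theta(\sqrt n)$ with $2q^2\leqslant n$, and let $\mu$ and $k$ be as in Lemma \ref{lem3}. Put $D=\lceil p\rceil$ and $M=\lfloor(\mu/D)^p/100\rfloor$. For large $n$ we have $D\leqslant\mu$ and $1\leqslant M\leqslant q^D$. As in Nisan and Wigderson (1994), let $E_1,\ldots,E_M\subseteq E=\mathbb{F}_q^2$ be the graphs of distinct polynomials of degree less than $D$. They have size $q$ and meet pairwise in fewer than $D$ points. Let $H_{a,J}$ and $h_{a,j}$ be the copies on $E_a$ of the objects in Lemma \ref{lem3}.

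1) Define
\[
f_{a,j}(S)=h_{a,j}(S\cap E_a)+h_{a,j}(E_a\setminus S)-\mu.
\]
This function is normalized, symmetric and submodular, and it is nonnegative because $h_{a,j}(E_a)=\mu$. If $|S\cap E_a|\leqslant\mu$, then $|E_a\setminus S|\geqslant2\mu$, so $f_{a,j}(S)=h_{a,j}(S\cap E_a)$. This applies to every set $S=H_{a',J}$. On such a set, each term with $a\neq a'$ is at most $D$ before it is raised to the power $p$. These terms contribute at most $MkD^p\leqslant0.01k\mu^p$ in total.

Let $w_{a,j}$ be a $0.01$-sparsifier, and put $W_a=\sum_jw_{a,j}$ and $J_a=\{j:w_{a,j}>0\}$. Evaluation at $H_{a,\emptyset}$ gives $W_a\mu^p\leqslant1.01^2k\mu^p$, so $W_a\leqslant1.03k$ for every $a$. At $H_{a,J_a}$, the weighted sum is therefore at most
\[
1.03k\,(3\mu/4)^p+1.03\,MkD^p\leqslant0.79\,k\mu^p.
\]
The true sum there is at least $(k-|J_a|)\mu^p$. Hence $0.99(k-|J_a|)\leqslant0.79k$, which gives $|J_a|\geqslant k/5$. The size is at least $Mk/5=\Omega(q^{p+1})=\Omega(n^{(p+1)/2})$.

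2) Add a set $U$ of $q^2$ further elements, and put
\[
f_{u,a,j}(S)=1\{u\in S\}\,h_{a,j}(E_a\setminus S),\qquad u\in U.
\]
These functions are normalized and submodular by Lemma \ref{lem2}. At $S=\{u\}\cup(E\setminus H_{a',J})$, only the terms with index $u$ are nonzero, and they equal $h_{a,j}(H_{a',J}\cap E_a)$. The argument of part 1) thus applies to each $u$ separately. The size is at least $q^2Mk/5=\Omega(n^{(p+3)/2})$. \qed

\section{References}

\begin{enumerate}[{[}1{]}]
\item Andoni, A., Chen, J., Krauthgamer, R., Qin, B., Woodruff, D. P., and Zhang, Q. (2016). On sketching quadratic forms. In {\it Proceedings of ITCS}.
\item Balcan, M.-F. and Harvey, N. J. A. (2018). Submodular functions: learnability, structure, and optimization. {\it SIAM Journal on Computing} {\bf 47}, 703--754.
\item Batson, J., Spielman, D. A., and Srivastava, N. (2012). Twice-Ramanujan sparsifiers. {\it SIAM Journal on Computing} {\bf 41}, 1704--1721.
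\item Bencz\'ur, A. A. and Karger, D. R. (1996). Approximating $s$-$t$ minimum cuts in $\tilde O(n^2)$ time. In {\it Proceedings of STOC}.
\item B\'erczi, K., Kir\'aly, T., Schwarcz, T., Yamaguchi, Y., and Yokoi, Y. (2023). Hypergraph characterization of split matroids. {\it Journal of Combinatorial Theory {\rm A}} {\bf 194}.
\item Borell, C. (1974). Convex measures on locally convex spaces. {\it Arkiv f\"or Matematik} {\bf 12}, 239--252.
\item Chen, Y., Khanna, S., and Nagda, A. (2020). Near-linear size hypergraph cut sparsifiers. In {\it Proceedings of FOCS}.
\item Eisner, M. J. and Severance, D. G. (1976). Mathematical techniques for efficient record segmentation in large shared databases. {\it Journal of the ACM} {\bf 23}, 619--635.
\item Fithian, W. and Hastie, T. (2014). Local case-control sampling: efficient subsampling in imbalanced data sets. {\it The Annals of Statistics} {\bf 42}, 1693--1724.
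\item Fujishige, S. (1980). Lexicographically optimal base of a polymatroid with respect to a weight vector. {\it Mathematics of Operations Research} {\bf 5}, 186--196.
\item Horvitz, D. G. and Thompson, D. J. (1952). A generalization of sampling without replacement from a finite universe. {\it Journal of the American Statistical Association} {\bf 47}, 663--685.
\item Jambulapati, A., Lee, J. R., Liu, Y. P., and Sidford, A. (2023). Sparsifying sums of norms. In {\it Proceedings of FOCS}.
\item Kenneth, Y. and Krauthgamer, R. (2024). Cut sparsification and succinct representation of submodular hypergraphs. In {\it Proceedings of ICALP}.
\item Khanna, S., Putterman, A., and Sudan, M. (2024). Almost-tight bounds on preserving cuts in classes of submodular hypergraphs. In {\it Proceedings of ICALP}.
\item Kiefer, J. and Wolfowitz, J. (1960). The equivalence of two extremum problems. {\it Canadian Journal of Mathematics} {\bf 12}, 363--366.
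\item Langberg, M. and Schulman, L. J. (2010). Universal $\eps$-approximators for integrals. In {\it Proceedings of SODA}.
\item Ledoux, M. and Talagrand, M. (1991). {\it Probability in Banach Spaces}. Springer, Berlin.
\item Li, P. and Milenkovic, O. (2018). Submodular hypergraphs: $p$-Laplacians, Cheeger inequalities and spectral clustering. In {\it Proceedings of ICML}.
\item Nisan, N. and Wigderson, A. (1994). Hardness vs randomness. {\it Journal of Computer and System Sciences} {\bf 49}, 149--167.
\item Oko, K., Sakaue, S., and Tanigawa, S. (2023). Nearly tight spectral sparsification of directed hypergraphs. In {\it Proceedings of ICALP}.
\item Rafiey, A. and Yoshida, Y. (2022). Sparsification of decomposable submodular functions. In {\it Proceedings of AAAI}.
\item Rudelson, M. (1999). Random vectors in the isotropic position. {\it Journal of Functional Analysis} {\bf 164}, 60--72.
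\item Schrijver, A. (2000). A combinatorial algorithm minimizing submodular functions in strongly polynomial time. {\it Journal of Combinatorial Theory {\rm B}} {\bf 80}, 346--355.
\item Shen, X., Chen, K., and Yu, W. (2020). Surprise sampling: improving and extending the local case-control sampling. {\it arXiv:2007.02633}.
\item Szarek, S. J. (1976). On the best constants in the Khinchin inequality. {\it Studia Mathematica} {\bf 58}, 197--208.
\item Yoshida, Y. (2019). Cheeger inequalities for submodular transformations. In {\it Proceedings of SODA}.
\end{enumerate}

\end{document}
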